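\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{qn}[theorem]{Question}
\renewcommand{\labelenumi}{(\alph{enumi})}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Kb}{\overline{K}}

\begin{document}
\title{Hilbert irreducibility for abelian varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the fibres of a ramified cover of an abelian variety above the points
of a Zariski-dense subgroup. Over a finitely generated field of positive
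characteristic, we prove that the subgroup contains a coset of finite index,
none of whose points lifts to the cover. So abelian varieties with dense
rational points over such fields have the weak Hilbert property. The
corresponding theorem in characteristic zero is due to Corvaja, Demeio,
Javanpeykar, Lombardo and Zannier.

Our main theorem allows a torus as a direct factor, wild ramification, and
function fields over an arbitrary field of constants. It shows that every
abelian variety over a function field, of any characteristic, acquires the weak
Hilbert property over a finite extension.
\end{abstract}

\section{Introduction}

Hilbert showed in 1892 that an irreducible cover of the projective line over a
number field has infinitely many irreducible rational fibres. For an abelian
variety $A$ over a number field $K$, one has to allow for isogenies: by the
Mordell--Weil theorem, the rational points of finitely many translates of the
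doubling map account for all of $A(K)$. Corvaja and Zannier~\cite{cz} suggested
that \'etale covers are the only obstacle, and made the following definition.

By a \emph{cover} of $A$ we mean a finite, surjective, generically \'etale
morphism $\pi:Y\to A$, with $Y$ normal and integral. It is \emph{ramified} if
it is not \'etale. Then $A$ has the \emph{weak Hilbert property} over $K$ if,
for any finite family of ramified covers $\pi_i:Y_i\to A$, the set
$A(K)\setminus\bigcup_i\pi_i(Y_i(K))$ is Zariski-dense.

Zannier~\cite{zannier} proved Hilbert irreducibility for dense cyclic subgroups
of tori, and of powers of a non-CM elliptic curve, over number fields. Corvaja,
Demeio, Javanpeykar, Lombardo and Zannier~\cite{cdjlz} proved it for dense
subgroups of all abelian varieties over finitely generated fields of
characteristic zero. Javanpeykar~\cite{jav} established the weak Hilbert
property, after a finite extension, over function fields of characteristic
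zero. See~\cite{fj} for a survey. In positive characteristic there are results
for semisimple groups~\cite{bg}, but the problem for abelian varieties has, as
far as we know, remained open. We settle it with the following theorem.

\begin{theorem}\label{t:fg}
Let $K$ be a finitely generated field of characteristic $p>0$, let $A$ be an
abelian variety over $K$, and let $\Omega$ be a Zariski-dense subgroup of
$A(K)$. Let $\pi_i:Y_i\to A$ be finitely many ramified covers. Then there is a
coset $C$ of a subgroup of finite index in $\Omega$ such that, for all
$\gamma\in C$ and all $i$,
\begin{enumerate}\itemsep0pt
\item the fibre $\pi_i^{-1}(\gamma)$ has no $K$-point;
\item this fibre is integral, provided that $\pi_i$ has no \'etale subcover of
degree greater than $1$.
\end{enumerate}
In particular, $A$ has the weak Hilbert property if $A(K)$ is Zariski-dense.
\end{theorem}

Together with~\cite{cdjlz}, this covers all finitely generated fields. In
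characteristic $p$ the result cannot be explained by a shortage of rational
points on the covers, since these may be Zariski-dense
(Example~\ref{e:frob}).

To state the general result, let $K$ be a finitely generated extension of an
arbitrary field $k$. Let $G=A\times T$ be the product of an abelian variety and
a torus over $K$. By an \emph{algebraic subgroup} we always mean a smooth
connected closed subgroup of $G_{\Kb}$. A point of $G(\Kb)$ is \emph{constant}
if some non-zero multiple of it lies in $h(G_0(\overline{k}))$, where $G_0$ is
a product of an abelian variety and a torus over $\overline{k}$, and
$h:(G_0)_{\Kb}\to G_{\Kb}$ is a homomorphism. A subgroup $\Omega$ of $G(K)$ is
\emph{nowhere constant} if its image in $G/H$ contains a non-constant point for
every proper algebraic subgroup $H$. If $k$ is finite, then the constant points
are the torsion points, and a finitely generated subgroup is nowhere constant
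if and only if it is Zariski-dense.

For a finite group $\Gamma$ of order $N$, a \emph{$\Gamma$-cover} of $G$ is a
$\Gamma$-torsor $Z\to U$, where $U$ is a dense open subset of $G$. If
$\gamma\in U(K)$, then the Galois action on the fibre over $\gamma$ defines a
subgroup $\Gamma_\gamma$ of $\Gamma$, up to conjugacy. Write $[m]$ for
multiplication by $m$ on $G$, and $\Gamma^\circ$ for the monodromy group of
$[N]^*Z$ over $\Kb$. This is the part of the monodromy which no isogeny can
remove (Lemma~\ref{l:stable}). It is normal in $\Gamma$ when $Z$ is connected.

\begin{theorem}\label{t:main}
Let $K$, $k$ and $G$ be as above, in any characteristic. Let $\Omega$ be a
finitely generated, nowhere constant subgroup of $G(K)$, and $Z\to U$ a
connected $\Gamma$-cover of $G$. Then there is a coset $C\subseteq U(K)$ of a
subgroup of finite index in $\Omega$ such that
$\Gamma^\circ\leqslant\Gamma_\gamma$ for all $\gamma\in C$.
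\end{theorem}

We also obtain the following.

\begin{theorem}\label{t:ff}
Let $K$ be a finitely generated transcendental extension of any field $k$, and
$A$ an abelian variety over $K$. If $A(K)$ is nowhere constant, then $A$ has
the weak Hilbert property over $K$. In every case, there is a finite extension
$L$ of $K$ over which $A$ has the weak Hilbert property.
\end{theorem}

In characteristic zero, the last sentence is Javanpeykar's theorem~\cite{jav},
which we do not use.

The overall plan of the proof is that of~\cite{zannier} and~\cite{cdjlz}. One
finds a torsion point whose fibre has a prescribed Frobenius element, and then
uses Kummer theory to find a point of $\Omega$ congruent to it. Jordan's
theorem on derangements turns these local statements into a global one.

In~\cite{cdjlz}, the problem is reduced to number fields by specialisation, and
to a single point by a product theorem. We need substitutes for both steps.
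Section~\ref{s:basic} reduces to a single point by an argument which makes no
reference to ramification. Section~\ref{s:kummer} establishes the Kummer theory
without using homotheties in the Galois image, which can be scarce in
characteristic $p$. The proofs are completed in Sections~\ref{s:frob}
and~\ref{s:proofs}, and the last two sections contain examples and a question.

\section{Basic results}\label{s:basic}

The algebraic subgroups of $G$ are the products of an abelian subvariety and a
subtorus. Each has a complement up to isogeny. So, for any homomorphism
$f:G\to G'$ with finite kernel between groups of this kind over $\Kb$, there is
a homomorphism $f'$ such that $f'f=[m]$ for some $m\geqslant1$.

\subsection{Covers and isogenies}

\begin{lemma}\label{l:stable}
Let $Z$ be a $\Gamma$-cover of $G$ over an algebraically closed field, with
$|\Gamma|=N$, and let $\Gamma(m)$ be the monodromy group of $[m]^*Z$. Then
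$\Gamma(N)\leqslant\Gamma(m)$ for all $m\geqslant1$, with equality if $N$
divides $m$.
\end{lemma}

\begin{proof}
Let $E$ be the function field of $G$, let $E'$ be that of a component of $Z$,
and let $E_m$ be the normal extension of $E$ defined by $[m]$. Then
$\Gamma(m)=\Gal(E'/E'\cap E_m)$. The separable part of $E_m/E$ is Galois, and
its group consists of translations by $m$-torsion points. So $E'\cap E_m$ is
the function field of an \'etale isogeny $G'\to G$, whose degree divides $N$.
The map $[N]$ factors through this isogeny, whence
$E'\cap E_m\subseteq E_N$. Finally, if $N$ divides $m$, then
$E_N\subseteq E_m$.
\end{proof}

Following~\cite{zannier}, we say that $Z$ \emph{satisfies (PB)} if $[m]^*Z$ is
geometrically connected for all $m\geqslant1$. By the lemma, it is enough to
check this for $m=N$. The condition is preserved by translations of $G$.

\subsection{Constant points}

The constant points form a subgroup of $G(\Kb)$, with torsion-free quotient.
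Homomorphisms carry constant points to constant points. By the opening remark
of this section, a homomorphism with finite kernel also carries non-constant
points to non-constant points.

It follows that any subset $\Omega$ of $G(\Kb)$ has a smallest algebraic
subgroup $H(\Omega)$ modulo which all its points are constant. Indeed, if $H_1$
and $H_2$ have this property, then so does the reduced identity component $H$
of their intersection, since $G/H\to G/H_1\times G/H_2$ has finite kernel. Thus
a subgroup $\Omega$ is nowhere constant precisely when $H(\Omega)=G$. Such a
subgroup is Zariski-dense, and its subgroups of finite index are also nowhere
constant.

\begin{lemma}\label{l:free}
If $k$ is algebraically closed and $T$ is split, then the quotient of $G(K)$ by
its subgroup of constant points is a free abelian group.
\end{lemma}

\begin{proof}
For $A$, the quotient is torsion-free, and it is finitely generated by the
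Lang--N\'eron theorem~\cite{conrad}. For $\Gm$, the quotient is
$K^\times/k^\times$, which embeds in the divisor group of a normal projective
model of $K$.
\end{proof}

\subsection{Reduction to one point}

\begin{prop}\label{p:direction}
Let $Z$ be a $\Gamma$-cover of $G$ satisfying (PB), and $\Omega$ a finitely
generated, nowhere constant subgroup of $G(K)$. Then there are an algebraic
subgroup $B$, elements $a,\omega\in\Omega$, and a decomposition $\omega=P+c$ in
$G(\Kb)$, such that
\begin{enumerate}\itemsep0pt
\item $P\in B(\Kb)$, and $\alpha P$ is non-constant for every non-zero
endomorphism $\alpha$ of $B$;
\item $c\in h(G_0(\overline{k}))$, for some $G_0$ and $h$ as in the definition
of a constant point;
\item the pull-back of $Z$ under $b\mapsto a+b$ is a $\Gamma$-cover of $B$
satisfying (PB).
\end{enumerate}
\end{prop}

\begin{proof}
We work over $\Kb$. For an algebraic subgroup $B$, define $\phi_B:G\times B\to G$
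by $\phi_B(u,b)=u+Nb$. This map differs from the first projection by an
automorphism of $G\times B$, so $\phi_B^*Z$ is connected. Let $\Gamma_B$ be the
monodromy group of its restriction to the geometric generic fibre of the first
projection. Then $\Gamma_B$ is a normal subgroup of $\Gamma$.

Let $\Delta$ be a maximal normal subgroup of $\Gamma$, and put $Z'=Z/\Delta$.
Let $H_\Delta$ be the sum of all the $B$ for which $\Gamma_B\leqslant\Delta$.
We claim that $H_\Delta\ne G$.

If $\Gamma_B\leqslant\Delta$, then $\phi_B^*Z'$ is generically the pull-back of
a torsor on the first factor. An isomorphism of torsors at the generic point of
a normal variety extends to any open set on which both torsors are defined. So
we may put $b=0$, and we see that the torsor on the first factor is $Z'$. We
write the conclusion as
\[Z'_{u+Nb}\cong Z'_u,\]
an isomorphism of torsors over the open subset of $G\times B$ where both sides
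are defined.

Suppose that $H_\Delta=G$. Then $G=B_1+\cdots+B_r$, with
$\Gamma_{B_i}\leqslant\Delta$ for all $i$. Applying the isomorphism $r$ times
gives $Z'_{u+N(b_1+\cdots+b_r)}\cong Z'_u$. Choose a homomorphism
$G\to B_1\times\cdots\times B_r$ whose composite with the sum map is $[m]$, for
some $m\geqslant1$. Then $Z'_{u+Nmy}\cong Z'_u$ over an open subset of
$G\times G$. On fixing $u\in U(\Kb)$, we find that a translate of $[Nm]^*Z'$ is
trivial. But this cover is connected, and has degree greater than $1$. The
claim is proved.

The elements of $\Omega$ which are constant modulo $H_\Delta$ therefore form a
proper subgroup with torsion-free quotient. Finitely many such subgroups cannot
cover $\Omega$. So we can choose $\omega\in\Omega$ lying in none of them, as
$\Delta$ varies. Put $B=H(\{\omega\})$. Then $B$ is contained in no $H_\Delta$,
and so $\Gamma_B=\Gamma$.

Hence the pull-back of $Z$ under $b\mapsto u+Nb$ is geometrically irreducible
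for generic $u$. The same then holds for all $u$ in a dense open subset of $G$,
by \cite[9.7.7]{ega}. This subset contains a point $a\in\Omega$, and
Lemma~\ref{l:stable} gives (c).

Finally, let $B'$ be a complement to $B$ up to isogeny. After replacing
$\omega$ by a multiple, we have $\omega=P+c$ with $P\in B(\Kb)$ and
$c\in B'(\Kb)$. The image of $c$ in $G/B$ is constant, so $c$ is constant. On
taking a further multiple we obtain (b). If $\alpha\ne0$ and $\alpha P$ were
constant, then $P$, and hence $\omega$, would be constant modulo the reduced
identity component of $\ker\alpha$. This contradicts the minimality of $B$, and
proves (a).
\end{proof}

\section{Division points}\label{s:kummer}

In this section, $k_0$ is a finitely generated field and $K_0$ is a finitely
generated regular extension of $k_0$. We put $k=\overline{k_0}$ and $K=K_0k$.
Let $\Pi=\Aut(\Kb/K_0)$, and let $\Pi_K=\Aut(\Kb/K)$, a normal subgroup of
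$\Pi$. Assume that $G$, the algebraic subgroup $B$, and a point $P$ of $B$ are
defined over $K_0$, and that $T$ is split over $K_0$. Let $\Pi_\infty$ be the
subgroup of $\Pi_K$ fixing every torsion point of $G$ whose order is prime to
the characteristic.

\begin{prop}\label{p:kummer}
Suppose that $\alpha P$ is non-constant for every non-zero endomorphism
$\alpha$ of $B$. Then there is a finite set $\Sigma_0$ of primes, containing
the characteristic if it is positive, with the following property. If $M$ has
no prime factor in $\Sigma_0$, and $Q\in B(\Kb)$ satisfies $MQ=P$, then the
homomorphism
\[\Pi_\infty\to B[M],\qquad \kappa\mapsto\kappa Q-Q,\]
is surjective.
\end{prop}

The outline of the proof is that of Ribet~\cite{ribet}. Over number fields,
the necessary vanishing of cohomology is usually obtained from homotheties;
see, for example, the appendix to~\cite{bhp}. We use instead the eigenvalues of
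one Frobenius element, together with an elementary lemma.

\begin{lemma}\label{l:chief}
Let $J$ be a finite subgroup of $\GL_r(\F_\lambda)$, where $\lambda$ is prime.
Let $\ell>r$ be a prime different from $\lambda$, and let $V$ be a chief factor
of $J$ which is an $\ell$-group. Then $J$ acts on $V$ through a group of order
dividing $r!$.
\end{lemma}

\begin{proof}
Write $V=J_1/J_2$, and let $D$ be a Sylow $\ell$-subgroup of $J_1$. Then $D$
maps onto $V$, and $J=J_1N_J(D)$ by the Frattini argument. Since $J_1$ acts
trivially on $V$, the action of $J$ is through a quotient of $N_J(D)/C_J(D)$.

The absolutely irreducible representations of $D$ in characteristic $\lambda$
have $\ell$-power degree, and $\ell>r$. So $D$ is diagonalisable over
$\overline{\F}_\lambda$. The group $N_J(D)/C_J(D)$ permutes faithfully the
characters of $D$ which occur, and there are at most $r$ of these.
\end{proof}

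\paragraph{Proof of Proposition~\ref{p:kummer}}
A subgroup of $B[M]$ is the whole group if multiplication by $M/\ell$ maps it
onto $B[\ell]$ for each prime $\ell$ dividing $M$. So it suffices to treat
$M=\ell$, for all sufficiently large primes $\ell$.

Let $r=2\dim A+\dim T$, and write $\End(B)$ for the ring of endomorphisms
defined over $K_0$. We first check that the following hold when $\ell$ is large.
\begin{enumerate}
\item No simple $\Pi$-submodule of $G[\ell]$ is a composition factor of the
module $\End_{\F_\ell}(A[\ell])\oplus\End_{\F_\ell}(T[\ell])$. On no such
submodule does $\Pi$ act through a group of order dividing $r!$.
\item The $\Pi$-module $G[\ell]$ is semisimple, and each $\Pi$-endomorphism of
$B[\ell]$ is induced by an element of $\End(B)$.
\item $H^1(\Gal(K(G[\ell])/K),B[\ell])=0$.
\item If $\alpha\in\End(B)\setminus\ell\End(B)$, then $\alpha P\notin\ell B(K)$.
\end{enumerate}

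For (a), fix a Frobenius element of $\Pi$ at a closed point of good reduction
on a model of $K_0$. Let $q$ be the order of the residue field. The eigenvalues
of this element on the $\ell$-adic Tate module are algebraic integers
independent of $\ell$. They have absolute value $q^{1/2}$ on $A$, and equal $q$
on $T$. So no eigenvalue is an $r!$-th root of unity, or the ratio of two
eigenvalues from the same factor. These finitely many inequalities persist
modulo all primes above $\ell$, if $\ell$ is large, and (a) follows. In the
same way, $A[\ell]$ and $T[\ell]$ have no common composition factor.

Given this last remark, (b) reduces to the cases of a split torus, where it is
clear, and of an abelian variety. The latter is a theorem of
Zarhin~\cite[Corollaries 2.3 and 2.7]{zarhin} in positive characteristic, and
of Faltings and Zarhin in characteristic zero (see \cite[\S3]{faltings}
and~\cite{zarhin85}).

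For (c), we use Nori's theorem~\cite[Theorem E]{nori}: if $\ell$ is large in
terms of $r$, and a subgroup $J$ of $\GL_r(\F_\ell)$ acts semisimply, then
$H^1(J,\F_\ell^r)=0$. By (b) and Clifford's theorem, this applies to the image
of $\Pi_K$ on $G[\ell]$. Moreover, $B[\ell]$ is a direct summand of $G[\ell]$.

For (d), the map $\alpha\mapsto\alpha P$ embeds $\End(B)$ in the quotient of
$B(K)$ by its constant points. This quotient is free abelian by
Lemma~\ref{l:free}. So the image has finite index in its saturation, and (d)
holds whenever $\ell$ does not divide this index.

Now take $\ell>r$ satisfying (a)--(d). The image $W$ of $\Pi_\infty$ in
$B[\ell]$ is a $\Pi$-submodule. Suppose that it is proper. By (b), there is
$\alpha\in\End(B)\setminus\ell\End(B)$ with $\alpha W=0$. Then the cocycle
\[f:\Pi\to B[\ell],\qquad f(\kappa)=\alpha(\kappa Q-Q),\]
vanishes on $\Pi_\infty$.

Let $\Pi_\ell$ be the kernel of the action of $\Pi_K$ on $G[\ell]$. The
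restriction of $f$ to $\Pi_\ell$ is a $\Pi$-equivariant homomorphism. It
factors through the image of $\Pi_\ell$ in $\Aut(G[m])$, for some $m$ prime to
the characteristic. If it is non-zero, then by (b) some simple submodule $V$ of
$B[\ell]$ is a $\Pi$-chief factor of this image. So $V$ is a $\Pi$-chief factor
of the image of $\Pi_\ell$ in $\Aut(G[\lambda^j])$, for some prime power
$\lambda^j$. There are two possibilities.
\begin{itemize}
\item $\lambda=\ell$. The image is then trivial modulo $\ell$. The congruence
filtration shows that $V$ is a composition factor of
$\End_{\F_\ell}(A[\ell])\oplus\End_{\F_\ell}(T[\ell])$.
\item $\lambda\ne\ell$. The kernel of reduction modulo $\lambda$ is a
$\lambda$-group, so $V$ is a chief factor of the image of $\Pi$ in
$\GL_r(\F_\lambda)$. By Lemma~\ref{l:chief}, the group $\Pi$ acts on $V$
through a group of order dividing $r!$.
\end{itemize}
Both contradict (a). So $f$ vanishes on $\Pi_\ell$, and by (c) its restriction
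to $\Pi_K$ is a coboundary. This means that $\alpha P\in\ell B(K)$, contrary
to~(d). \qed

\section{Frobenius elements}\label{s:frob}

We use two standard forms of Chebotarev's theorem; see
\cite[Chapter 9]{serre:nx}. First, consider a connected Galois \'etale cover of
a normal integral scheme of finite type over $\mathbb{Z}$. Every element of its
group is a Frobenius element at some point with values in a finite field.
Second, consider a Galois \'etale cover of a geometrically irreducible variety
over a finite field $F_0$. The Frobenius elements at points over the extension
of degree $e$ lie in one coset of the geometric monodromy group, the $e$-th
power of the coset for $F_0$. By the Lang--Weil estimate, every element of this
coset occurs if $e$ is large.

We need to combine these two statements.

\begin{lemma}\label{l:cheb}
Let $X\to S$ be a smooth morphism of normal integral schemes of finite type
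over $\mathbb{Z}$, with geometrically irreducible generic fibre. Let $K_0$ and
$k_0$ be their function fields. Let $L$ be a finite Galois extension of $K_0$,
and let $\tau\in\Gal(L/K_0)$ restrict to an $N$-th power in
$\Gal((L\cap\overline{k_0})/k_0)$. Then each dense open subset of $X$ has a
point $x$, with values in a finite field $F'$, such that
\begin{enumerate}\itemsep0pt
\item $L$ is unramified at $x$, and $\tau$ is a Frobenius element at $x$;
\item the image of $x$ in $S(F')$ is defined over a subfield $F_0$ for which
$N$ divides $[F':F_0]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X'$ and $S'$ be the normalisations of $X$ in $L$ and of $S$ in
$L\cap\overline{k_0}$. After shrinking $X$ and $S$, we may assume that $X$ lies
in the given open set, that $X'\to X$ and $S'\to S$ are \'etale, and that
$X'\to S'$ has geometrically irreducible fibres. Write the restriction of
$\tau$ as $\varphi^N$. Choose $s\in S(F_0)$, with $F_0$ finite, at which
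$\varphi$ is a Frobenius element. Now apply the second form of Chebotarev's
theorem to the fibre $X_s$, with $e=N(1+j[L:K_0])$ and $j$ large.
\end{proof}

The next result is the main step.

\begin{prop}\label{p:class}
Suppose that $k$ is algebraically closed. Let $Z\to U$ be a $\Gamma$-cover of
$G$ satisfying (PB), let $\Omega$ be a finitely generated, nowhere constant
subgroup of $G(K)$, and let $g\in\Gamma$. Then there is a coset
$C\subseteq U(K)$ of a subgroup of finite index in $\Omega$ such that, for
every $\gamma\in C$, the group $\Gamma_\gamma$ contains a conjugate of $g$.
\end{prop}

\begin{proof}
Take $B$, $a$ and $\omega=P+c$ from Proposition~\ref{p:direction}.

\subparagraph{Step 1: a model.}
A finite extension of $K$ can only make the groups $\Gamma_\gamma$ smaller. So
we may assume that $T$ is split, and that $B$, $P$, $c$ and $h$ are defined
over $K$.

Choose a finitely generated subfield $k_0$ of $k$, and a finitely generated
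regular extension $K_0$ of $k_0$ with $K=K_0\otimes_{k_0}k$ up to taking
fractions, over which all the data are defined. These include $Z$, the points
of $\Omega$, the splitting of $T$, and a preimage of $c$ in $G_0(k)$. Since $K$
is a regular extension of $K_0\overline{k_0}$, the groups $\Gamma_\gamma$ are
unchanged if we replace $k$ by $\overline{k_0}$. We do so, and use the notation
of Section~\ref{s:kummer}. Condition (a) of Proposition~\ref{p:direction} still
holds, and $c$ is divisible in $G(K)$ because $G_0(k)$ is divisible.

Choose $X\to S$ as in Lemma~\ref{l:cheb}, with function fields $K_0$ and $k_0$.
After shrinking $X$, we may suppose that $G$, $B$, $U$ and $Z$ extend over $X$,
and that $P$ and the points of $\Omega$ extend to sections. We keep the same
letters for the extensions. By \cite[9.7.7]{ega} and Lemma~\ref{l:stable}, we
may also suppose that the pull-back of $Z$ under $b\mapsto a+b$ satisfies (PB)
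on every fibre of $B\to X$.

\subparagraph{Step 2: a torsion point.}
Fix a closed point $x_1$ of $X$. Choose a prime above $x_1$ in the
normalisation of $X$ in $\Kb$, and a Frobenius element $\sigma_1\in\Pi$ at this
prime. Let $F_1$ be the extension of degree $N=|\Gamma|$ of the residue field
of $x_1$. In this step, points of $G$ over finite fields are taken in the fibre
over $x_1$.

Put $n_1=|G(F_1)|$. Let $\Sigma$ consist of the primes in $\Sigma_0$, the
characteristic of $F_1$, and the primes dividing $Nn_1$. Let $d$ be a large
prime, let $F$ be the extension of $F_1$ of degree $d$, and put
$\sigma=\sigma_1^{Nd}$.

For $\ell\in\Sigma$, the group of points of $G(\overline{F})$ killed by
$\ell n_1$ is finite, and we may assume that $d$ is prime to the order of
Frobenius on it. Any of its points defined over $F$ is then defined over $F_1$.
Hence the $\ell$-primary parts of $G(F)$ and $G(F_1)$ agree. So
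\[|G(F)|=n_1M,\]
where $M$ has no prime factor in $\Sigma$. In particular, the $M$-primary part
of $G(F)$ is killed by $M$.

The pull-back of $Z$ under $y\mapsto a(x_1)+n_1y$ is a geometrically connected
$\Gamma$-cover of the fibre of $B$. Since $d$ is large, there is $y\in B(F)$ at
which $g$ is a Frobenius element. The point $z=n_1y$ is killed by $M$, so it is
the reduction of a unique point $\zeta\in B[M]$. Reduction is bijective and
equivariant on the points of finite \'etale schemes. Therefore:
\begin{enumerate}\itemsep0pt
\item $\sigma$ fixes $\zeta$, the point $a+\zeta$ lies in $U$, and $\sigma$
acts on the fibre of $Z$ over $a+\zeta$ through the conjugacy class of $g$;
\item every point of $G[M^2]$ fixed by $\sigma$ lies in $G[M]$;
\item $\sigma$ fixes some point $Q_2\in G(\Kb)$ with $MQ_2=c$.
\end{enumerate}
For (c), note that $c(x_1)$ lies in $G(F_1)$, and so has order prime to $M$.

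\subparagraph{Step 3: adjusting $\sigma$.}
Choose $Q_1\in B(\Kb)$ with $MQ_1=P-\zeta$. Since $\sigma$ fixes $P-\zeta$, we
have $\sigma Q_1-Q_1\in B[M]$.

The group $\Pi_\infty$ fixes all the $M$-division points of $\zeta$. So, by
Proposition~\ref{p:kummer}, the map $\kappa\mapsto\kappa Q_1-Q_1$ sends
$\Pi_\infty$ onto $B[M]$. The subgroup of $\Pi_\infty$ acting trivially on the
fibre of $Z$ over $a+\zeta$ has index dividing $N$. As $N$ is prime to $M$,
this subgroup also maps onto $B[M]$. Choose $\kappa$ in it such that
$\tau=\kappa\sigma$ fixes $Q_1$.

Since $c$ is divisible in $G(K)$, its $M$-division points are fixed by
$\Pi_\infty$. Thus $\tau$ has all three properties (a)--(c) of $\sigma$. In
addition, it fixes the point $Q=Q_1+Q_2$, which satisfies
\[MQ=\omega-\zeta.\]
Finally, $\kappa$ acts trivially on $k$. So the restriction of $\tau$ to $k$ is
that of $\sigma_1^{Nd}$, which is an $N$-th power.

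\subparagraph{Step 4: a new point of $X$.}
Let $L$ be a finite Galois extension of $K_0$ over which $G[M^2]$, the point
$Q$, and the points of $Z$ over $a+\zeta$ are defined. Apply
Lemma~\ref{l:cheb} to $\tau$, on an open subset of $X$ where $M$ is invertible
and all conjugates of $a+\zeta$ reduce into $U$. We obtain $x\in X(F')$, and a
prime of $L$ above $x$ with Frobenius element $\tau$. From now on, we work in
the fibre over $x$.

Let $z'\in G(F')$ be the reduction of $\zeta$. By (a), the point $a(x)+z'$ lies
in $U(F')$, and $g$ is a Frobenius element there. By (b), the $M$-primary part
of $G(F')$ is killed by $M$. Since $\tau$ fixes $Q$, we have
\[\omega(x)-z'\in MG(F'),\]
and so the order $n'$ of $\omega(x)-z'$ is prime to $M$. Choose an integer $n$
with $n\equiv1\pmod M$ and $n\equiv0\pmod{n'}$. Then $n\omega(x)=nz'=z'$.

\subparagraph{Step 5: the coset.}
Let
\[C=\{\gamma\in\Omega:\gamma(x)=a(x)+z'\}.\]
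This set contains $a+n\omega$. Since $G(F')$ is finite, it is a coset of a
subgroup of finite index.

Take $\gamma\in C$. The section $\gamma$ lies in $U$ over an open subset
$X_\gamma$ of $X$ containing $x$. The $\Gamma$-torsor $\gamma^*Z$ on $X_\gamma$
has $g$ as a Frobenius element at $x$. So the image $\widetilde\Gamma_\gamma$
of $\Pi$ in $\Gamma$ contains a conjugate $g'$ of $g$. It remains to show that
$g'$ lies in $\Gamma_\gamma$, which is the image of $\Pi_K$.

The quotient $\widetilde\Gamma_\gamma/\Gamma_\gamma$ is the Galois group of an
extension $k_2$ of $k_0$, whose degree divides $N$. Let $S_2$ be the
normalisation of $S$ in $k_2$. As $X_\gamma\to S$ is smooth, the scheme
$X_\gamma\times_SS_2$ is normal. So it is the \'etale cover of $X_\gamma$
corresponding to this quotient, and $S_2\to S$ is \'etale over the image of
$X_\gamma$. By Lemma~\ref{l:cheb}(b), the image of $g'$ in $\Gal(k_2/k_0)$ is
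an $N$-th power. Hence it is trivial, as required.
\end{proof}

\section{Proofs of the theorems}\label{s:proofs}

\paragraph{Proof of Theorem~\ref{t:main}}
We may replace $k$ by $\overline{k}$, and $K$ by a finite extension of
$K\overline{k}$. In this way we arrange that some component $Z'$ of $[N]^*Z$ is
geometrically connected. Then $Z'$ is a $\Gamma^\circ$-cover of $G$, and it
satisfies (PB) by Lemma~\ref{l:stable}.

Let $g_1,\ldots,g_t$ represent the conjugacy classes of $\Gamma^\circ$. We
construct cosets $\Omega=C_0\supseteq C_1\supseteq\cdots\supseteq C_t$ of
subgroups of finite index, such that the Galois group of each fibre of $Z'$
over $C_i$ contains a conjugate of $g_i$. Given $C_{i-1}=a_i+\Omega_i$, we
obtain $C_i$ by applying Proposition~\ref{p:class} to $\Omega_i$ and the
translate of $Z'$ by $a_i$.

By Jordan's theorem~\cite{serre:jordan}, the action of a finite group on the
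cosets of a proper subgroup has a derangement. That is, a proper subgroup
misses some conjugacy class. So every fibre of $Z'$ over $C_t$ has Galois group
$\Gamma^\circ$. The fibre of $Z'$ over $\gamma$ is part of the fibre of $Z$
over $N\gamma$. Hence $C=NC_t$ has the required property. \qed

\paragraph{Proof of Theorem~\ref{t:fg}}
Take $k=\F_p$. The group $\Omega$ is finitely generated by the Lang--N\'eron
theorem, and it is nowhere constant because it is Zariski-dense. Let $U$ be a
dense open subset of $A$ over which all the $\pi_i$ are \'etale. Let $Z\to U$
be a connected $\Gamma$-cover dominating all of them, and let $C$ be given by
Theorem~\ref{t:main}.

The group $\Gamma$ acts transitively on a geometric fibre of $\pi_i$. The
orbits of the normal subgroup $\Gamma^\circ$ all have the same size, and they
define an intermediate cover $Y_i\to Y_i'\to A$. Since $\Gamma^\circ$ acts
trivially on the fibre of $Y_i'$, the function field of $Y_i'$ lies in the
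extension obtained from the \'etale part of $[N]$ and a separable extension of
$K$. So $Y_i'\to A$ is \'etale.

As $\pi_i$ is ramified, we have $Y_i'\ne Y_i$. Thus $\Gamma^\circ$ has no fixed
point on the fibre, which gives (a). Under the hypothesis of (b) we have
$Y_i'=A$, so $\Gamma^\circ$ is transitive and the fibre is integral. The last
statement follows because $C$ is Zariski-dense. \qed

\paragraph{Proof of Theorem~\ref{t:ff}}
Suppose that $A(K)$ is nowhere constant. If $\Omega$ is a finitely generated
subgroup with $H(\Omega)\ne A$, then we can increase the dimension of
$H(\Omega)$ by adjoining one more point of $A(K)$. So some finitely generated
subgroup is nowhere constant. The preceding proof applies to this subgroup
without change.

For the second statement, write $A_{\Kb}$ as a sum of simple abelian
subvarieties $A_j$. We claim that each $A_j$ has a non-constant point. If $A_j$
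is isogenous to an abelian variety $A_0$ defined over $\overline{k}$, then the
constant points of $A_0$ are those of $A_0(\overline{k})$, and there are others
since $\Kb\ne\overline{k}$. Otherwise the constant points of $A_j$ are its
torsion points. There are others because $\Kb$ is not algebraic over a finite
field \cite[Theorem 10.1]{frey}.

Let $L$ be a finite extension of $K$ over which these points are defined. If
$H$ is a proper algebraic subgroup of $A$, then some $A_j\to A/H$ has finite
kernel. So $A(L)$ is nowhere constant, and the first statement applies. \qed

\section{Examples}

The first example shows that, in Theorem~\ref{t:fg}, the points which do lift
can be Zariski-dense.

\begin{ex}\label{e:frob}
Let $E$ be an elliptic curve over $\F_q$, and $\pi:Y\to E$ a ramified cover with
$Y$ geometrically connected. Put $K=\F_q(Y)$. The generic point of $Y$ and its
images under the powers of Frobenius are distinct points of $Y(K)$. So
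$\pi(Y(K))$ is infinite, although $Y$ has genus at least $2$.
\end{ex}

The next two examples explain our hypotheses.

\begin{ex}
Let $A\ne0$ be an abelian variety over a finitely generated field $K$ of
characteristic $p$. The map $[p]$ is finite and surjective, and is not \'etale.
The rational points of finitely many of its translates map onto $A(K)$. So the
covers in Theorem~\ref{t:fg} must be assumed to be generically \'etale.
\end{ex}

\begin{ex}
Let $k$ be algebraically closed, and let $G$ and $Z$ be defined over $k$. Then
$\Gamma_\gamma=1$ for all $\gamma\in U(k)$. If $G\ne0$ and $k$ is not algebraic
over a finite field, then $G(k)$ has finitely generated Zariski-dense subgroups.
So density alone would not suffice in Theorem~\ref{t:main}.
\end{ex}

For tori, Theorem~\ref{t:main} also applies to some \'etale covers. For
example, the cover $y^p-y=x$ of $\Gm$ in characteristic $p$ satisfies (PB).

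As an illustration of the case of tori, we deduce a form of Pisot's $d$-th root
conjecture in positive characteristic. The original conjecture was proved by
Zannier~\cite{pisot}, and the deduction below follows~\cite{zannier}. A
\emph{power sum} over a field is a sequence $u(n)=\sum_ib_i\beta_i^n$, where
the $b_i$ and $\beta_i$ are finitely many non-zero elements of the field.

\begin{cor}
Let $K$ be a finitely generated field of characteristic $p$, and let $d$ be
prime to $p$. Let $u$ be a power sum over $K$ such that $u(n)$ is a $d$-th
power in $K$ for all large $n$. Then there is $m\geqslant1$ such that each
sequence $n\mapsto u(j+mn)$ is the $d$-th power of a power sum over $\Kb$.
\end{cor}

\begin{proof}
After splitting into arithmetic progressions, we may assume that the $\beta_i$
generate a free abelian group, with basis $\theta_1,\ldots,\theta_t$. The point
$P=(\theta_1,\ldots,\theta_t)$ generates a Zariski-dense subgroup of $\Gm^t$,
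and $u(n)=f(P^n)$ for a Laurent polynomial $f$. We may assume that $f\ne0$.

Let $Z$ be the Galois closure of the cover $y^d=f$, with group $\Gamma$ of
order $N$. The group $\Gamma^\circ$ multiplies $y$ by $d$-th roots of unity. If
it were non-trivial, then Theorem~\ref{t:main} would give an arithmetic
progression of $n$ for which $u(n)$ is not a $d$-th power in $K$. So
$f(x_1^N,\ldots,x_t^N)$ is the $d$-th power of a Laurent polynomial over $\Kb$.
Substituting $x_i=\theta_i^{j/N}\theta_i^n$ gives the result.
\end{proof}

\section{A further question}

We have treated only those semiabelian varieties which are products. For a
non-split extension of an abelian variety by a torus, Kummer theory can fail,
because of the deficient points of Jacquinot and Ribet~\cite{jr}. So our proof
does not answer the following question.

\begin{qn}
Does Theorem~\ref{t:main} hold for every semiabelian variety over a function
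field of positive characteristic?
\end{qn}

\begin{thebibliography}{99}

\bibitem{bg}
L. Bary-Soroker and D. Garzoni,
Hilbert's irreducibility theorem via random walks, arXiv:2202.05010.

\bibitem{bhp}
M. Bays, B. Hart and A. Pillay,
Universal covers of commutative finite Morley rank groups, arXiv:1403.4883.

\bibitem{conrad}
B. Conrad,
Chow's $K/k$-image and $K/k$-trace, and the Lang--N\'eron theorem,
\textit{Enseign. Math.} \textbf{52} (2006), 37--108.

\bibitem{cdjlz}
P. Corvaja, J. L. Demeio, A. Javanpeykar, D. Lombardo and U. Zannier,
On the distribution of rational points on ramified covers of abelian varieties,
\textit{Compos. Math.} \textbf{158} (2022), 2109--2155.

\bibitem{cz}
P. Corvaja and U. Zannier,
On the Hilbert property and the fundamental group of algebraic varieties,
\textit{Math. Z.} \textbf{286} (2017), 579--602.

\bibitem{faltings}
G. Faltings,
Complements to Mordell, in \textit{Rational Points (Bonn, 1983/84)},
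Vieweg, Braunschweig, 1984, pp.~203--227.

\bibitem{fj}
A. Fehm and A. Javanpeykar,
Hilbert properties of varieties, arXiv:2511.18431.

\bibitem{frey}
G. Frey and M. Jarden,
Approximation theory and the rank of abelian varieties over large algebraic
fields, \textit{Proc. London Math. Soc.} (3) \textbf{28} (1974), 112--128.

\bibitem{ega}
A. Grothendieck,
\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie,
\textit{Publ. Math. IH\'ES} \textbf{28} (1966).

\bibitem{jr}
O. Jacquinot and K. A. Ribet,
Deficient points on extensions of abelian varieties by $\Gm$,
\textit{J. Number Theory} \textbf{25} (1987), 133--151.

\bibitem{jav}
A. Javanpeykar,
Hilbert irreducibility for abelian varieties over function fields of
characteristic zero, arXiv:2507.21468.

\bibitem{nori}
M. V. Nori,
On subgroups of $\GL_n(\F_p)$,
\textit{Invent. Math.} \textbf{88} (1987), 257--275.

\bibitem{ribet}
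K. A. Ribet,
Kummer theory on extensions of abelian varieties by tori,
\textit{Duke Math. J.} \textbf{46} (1979), 745--761.

\bibitem{serre:jordan}
J.-P. Serre,
On a theorem of Jordan,
\textit{Bull. Amer. Math. Soc.} \textbf{40} (2003), 429--440.

\bibitem{serre:nx}
J.-P. Serre,
\textit{Lectures on $N_X(p)$}, CRC Press, Boca Raton, 2012.

\bibitem{pisot}
U. Zannier,
A proof of Pisot's $d$th root conjecture,
\textit{Ann. of Math.} (2) \textbf{151} (2000), 375--383.

\bibitem{zannier}
U. Zannier,
Hilbert irreducibility above algebraic groups,
\textit{Duke Math. J.} \textbf{153} (2010), 397--425.

\bibitem{zarhin85}
Yu. G. Zarhin,
A finiteness theorem for unpolarized abelian varieties over number fields with
prescribed places of bad reduction,
\textit{Invent. Math.} \textbf{79} (1985), 309--321.

\bibitem{zarhin}
Yu. G. Zarhin,
Abelian varieties over fields of finite characteristic,
\textit{Cent. Eur. J. Math.} \textbf{12} (2014), 659--674; arXiv:1301.5594.

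\end{thebibliography}
\end{document}
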